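\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Mb}{\overline{\mathbf{M}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
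\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fE}{\mathfrak{E}}

\title[Toric covers of KSBA compactifications]{Toric covers of the KSBA compactifications of maximal Calabi--Yau complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hacking, Keel, and Yu conjectured that the stable pair compactification of a moduli space of polarized log Calabi--Yau pairs with maximal boundary is finitely covered by a toric variety. This is known for toric pairs and for surfaces. We construct such covers, in every dimension, for families of complete intersections in toric varieties whose equations have coprime squarefree leading terms. This proves the conjecture for large classes of pairs, including pairs on smooth cubic hypersurfaces and on birationally superrigid hypersurfaces. The torus acts nonlinearly on the coefficients of the equations. We find it by lifting the Frobenius of the parameter space modulo $p^2$.
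\end{abstract}
\maketitle

\section{Introduction}

Stable pairs in the sense of Koll\'ar, Shepherd-Barron, and Alexeev (KSBA) compactify a great many moduli spaces, but the result can rarely be described. Most of the exceptions are polarized Calabi--Yau pairs. For toric pairs, Alexeev \cite{Ale02} showed that the normalized compactification is the toric variety of a secondary polytope \cite{GKZ94}. Schaffler \cite{Sch22} used this to identify the compactified moduli space of $D_{1,6}$-polarized Enriques surfaces with a finite quotient of a toric variety, and compared it with a semitoric compactification. Semitoric descriptions were later established for K3 surfaces \cite{AE23} and for Enriques surfaces of degree $2$ \cite{AEGS25}. The toric description is expected to hold in the following generality.

\begin{conjecture}[Hacking--Keel--Yu {\cite[Conjecture 1.2]{HKY20}}]
\label{hky}
Let $Q$ be a connected component of the moduli space of triples $(X,E,\Theta)$, where $X$ is a smooth connected projective variety, $E\in|-K_X|$ is a simple normal crossing divisor with a $0$-stratum, and $\Theta$ is an ample divisor containing no $0$-stratum. Let $\overline{Q}$ be its closure in the moduli space of stable pairs $(X,E+\epsilon\Theta)$, $0<\epsilon\ll1$. Then there is a finite surjective morphism from a complete toric variety to $\overline{Q}$.
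\end{conjecture}

The conjecture comes from mirror symmetry. It was proved for certain del Pezzo surfaces in \cite{HKY20} and for all surfaces by Alexeev, Arg\"uz, and Bousseau \cite{AAB24}. Their proof starts from a toric model of the surface. In dimension at least three toric models need not exist, and $X$ need not even be rational \cite{Kal18}.

In this paper we treat complete intersections of any dimension. Let $A$ be a projective toric variety with Cox coordinates $z_1,\ldots,z_N$, partition the indices as $I_0\sqcup I_1\sqcup\ldots\sqcup I_c$, and write $z_I=\prod_{i\in I}z_i$. We consider the equations
\begin{equation}
\label{equations}
f_j=z_{I_j}g_j=0,\qquad g_j=1+\sum_{m\in M_j}a_mz^m,\qquad j=1,\ldots,c,
\end{equation}
where the exponents $m$ range over a fixed cone containing no line. The boundary is $z_{I_0}=0$. We allow any Calabi--Yau compactification $(X,E)$ of the complement of the boundary, and any polarization $L$ which comes from $A$ away from $E$ (see Definition~\ref{mci}).

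\begin{theorem}[Theorem~\ref{main}]
\label{intromain}
Let $(X,E,L)$ be a maximal complete intersection. Let $\Mb$ be the KSBA compactification of the family of pairs $(X,E+\epsilon\Theta)$ obtained by varying the coefficients $a_m$ and the divisor $\Theta\in|L|$. Then there is a finite surjective morphism from a projective toric variety to $\Mb$.
\end{theorem}

The case $c=0$ is that of toric pairs. Conjecture~\ref{hky} follows whenever the coefficients account for all deformations of $(X,E)$. We verify this for the logarithmic analogues of the Batyrev--Borisov complete intersections \cite{BB96} in smooth toric compactifications of $\mathbb{A}^d\times\mathbb{G}_m^k$ (Theorem~\ref{nef}). We also work out two explicit series.

\begin{theorem}[Theorem~\ref{examples}]
\label{introexamples}
Let $n\geq3$ and let $(Z,D)$ be a general $n$-dimensional pair of one of the following types.
\begin{enumerate}
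\item $Z\subseteq\PP^{n+c}$ has any Fano multidegree $(d_1,\ldots,d_c)$, $d_j\geq2$, and equations
\[
x_{j1}\cdots x_{jd_j}+y_1h_{j1}+\ldots+y_kh_{jk}=0,\qquad j=1,\ldots,c.
\]
Here the $x_{ji}$ and $y_l$ are the homogeneous coordinates, and $D=V(y_1\cdots y_k)$.
\item $Z\subseteq\PP^{n+1}$ is the hypersurface $x_0x_1\cdots x_n+g(x_1,\ldots,x_n)+yh=0$ of degree $n+1$, and $D=V(y)$.
\end{enumerate}
Then $(Z,D)$ has a crepant simple normal crossing model $(X,E)$ with a $0$-stratum, and Conjecture~\ref{hky} holds for $(X,E,\Theta)$ for every $\Theta$.
\end{theorem}

Type (1) contains smooth cubic threefolds, which are irrational \cite{CG72}. The hypersurfaces of type (2) are smooth, hence birationally superrigid \cite{dF13}.

The main difficulty is to find the torus. For $c=0$ it rescales the coefficients of $\Theta$. For $c>0$ rescaling the coefficients does not work, because new log canonical centers appear along subvarieties of the parameter space which are not toric (see Example~\ref{conic}). We show that a single polynomial change of coordinates makes all the relevant degenerations toric at once. There are three steps. First, for every prime $p$ we write down a lift of the Frobenius of the parameter space modulo $p^2$. Second, we prove that the divisors needed to resolve the map to $\Mb$ are invariant under these lifts. Third, we apply a Cartier operator to the Euler vector fields. The resulting vector fields are tangent to all the invariant divisors, and they integrate to a group containing the required torus.

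Several ingredients are borrowed. Frobenius splittings defined by a squarefree leading term were studied by Knutson \cite{Knu09}. Our lift is an explicit form of the canonical lift of a split variety due to Zdanowicz \cite{Zda18}. Achinger and Zdanowicz \cite{AZ21} used it to lift the Frobenius of moduli spaces of smooth ordinary Calabi--Yau varieties; see also \cite{BV23} for hypersurfaces. The operators on differential forms attached to a lift are classical \cite{BTLM97}, and the expectation that a lift forces a toric structure comes from \cite{AWZ21}. We do not settle Conjecture~\ref{hky} for all pairs, and Remark~\ref{limits} explains what is missing.

The paper is organized as follows. In \S\ref{family} we introduce the pairs. In \S\ref{prelim} we collect facts on stable pairs and Frobenius lifts. In \S\ref{linearization} we prove that invariant valuations can be made simultaneously monomial. The lift is constructed in \S\ref{lift} and compared with stable limits in \S\ref{stablelimits}. The main theorems are proved in \S\ref{study}. We work over $\mathbb{C}$ unless stated otherwise.

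\section{Maximal complete intersections}
\label{family}

\subsection{The equations}

Let $A$ be a projective toric variety with free class group and let $S$ be its Cox ring, with variables $z_1,\ldots,z_N$. Let $M$ be the kernel of the degree map $\ZZ^N\to\Cl(A)$ and let $G=\Hom(\Cl(A),\mathbb{G}_m)$. Fix a partition $\{1,\ldots,N\}=I_0\sqcup\ldots\sqcup I_c$ into nonempty sets and a convex cone $P\subseteq M_\mathbb{R}$ containing no line. For $j=1,\ldots,c$ define the finite set
\[
M_j=\{m\in P\cap M\mid m\neq0,\ z_{I_j}z^m\in S\},
\]
and let $f_j,g_j$ be as in \eqref{equations}.

\begin{observation}
\label{grobner}
Since $A$ is complete, every nonzero $m\in M$ has a negative entry. If $m\in M_j$, then its negative entries equal $-1$ and are indexed by elements of $I_j$. So the sets $M_j$ are disjoint and their elements are pairwise nonproportional. Fix $w_0\in\ZZ^N$ which pairs positively with all of them.

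Order the monomials of a given degree so that those of smaller $w_0$-weight are larger, breaking ties lexicographically. The leading terms of the $f_j$ are then the coprime squarefree monomials $z_{I_j}$. Hence, for any ring $B$ and any values $a_m\in B$, the $f_j$ form a Gr\"obner basis and
\[
R_B=B[z_1,\ldots,z_N,z_{I_0}^{-1}]/(f_1,\ldots,f_c)
\]
is a free $B$-module. A basis is given by the \emph{standard} monomials, those divisible by no $z_{I_j}$ with $j\geq1$. If $B$ is a field, then $R_B$ is a reduced complete intersection. Leading terms in $R_B$ always refer to this basis.
\end{observation}

Let $\KK=\Qb(a_m)$, viewed as a subfield of $\mathbb{C}$ by choosing algebraically independent values of the $a_m$. Let $\widehat{U}=\Spec(R_\mathbb{C})$. We assume that
\begin{itemize}
\item[$(*)$] $\widehat{U}$ is normal and irreducible, it meets $\mathbb{G}_m^N$, and the complement of its open subset lying over the smooth locus of $A$ has codimension at least $2$.
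\end{itemize}
That open subset is a $G$-torsor over a subvariety $U\subseteq A$. The $G$-invariant form
\[
\widehat{\omega}=\Res\frac{dz_1\wedge\ldots\wedge dz_N}{z_{I_0}f_1\cdots f_c}=\Res\frac{d\log z_1\wedge\ldots\wedge d\log z_N}{g_1\cdots g_c}
\]
on $\widehat{U}$ is the product of a volume form $\omega$ on $U$ and the standard invariant form on $G$.

\begin{definition}
\label{mci}
A \emph{maximal complete intersection} is a projective log canonical pair $(X,E)$, with $E$ reduced, together with an ample line bundle $L$, such that for some data as above:
\begin{enumerate}
\item $X\setminus E$ is isomorphic to $U$ in codimension $1$, and the divisor of $\omega$ on $X$ is $-E$;
\item $L$ corresponds on $U$ to the restriction of a class $\chi\in\Cl(A)$;
\item some member of $|L|$ contains no log canonical center of $(X,E)$.
\end{enumerate}
\end{definition}

\subsection{The section ring}

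A Laurent polynomial has \emph{$w$-weight at least $\lambda$} if all its exponents $\alpha$ satisfy $\langle\alpha,w\rangle\geq\lambda$. For a homogeneous element $h\in R_\mathbb{C}$, let $\nu_w(h)$ be the supremum of those $\lambda$ for which $h$ is represented, modulo $f_1,\ldots,f_c$, by such a Laurent polynomial.

\begin{lemma}
\label{places}
For each component $E_i$ of $E$ there is $w_i\in\ZZ^N$, nonnegative on all the $M_j$, such that $\nu_{w_i}(h)=\ord_{E_i}(h/z^\alpha)+\langle\alpha,w_i\rangle$ whenever $h$ and $z^\alpha$ have the same degree.
\end{lemma}

\begin{proof}
Let $U^\circ$ be the intersection of $U$ with the torus of $A$. Take a smooth complete fan refining the normal fans of the Newton polytopes of the $g_j$. By Bertini's theorem the closure of $U^\circ$ is smooth and transverse to the toric strata. Along the divisor cut out by a ray with primitive generator $w$, the order of $\omega$ is
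\[
-1-\sum_j\min_{m\in M_j\cup\{0\}}\langle m,w\rangle\geq-1.
\]
A divisor along which $\omega$ has a pole is therefore monomial at a stratum. After refining the fan, $E_i$ is a component of the divisor cut out by some $w$ which is nonnegative on all the $M_j$. Lift $w$ to $w_i\in\ZZ^N$. The formula holds if this divisor is irreducible.

Its open part is the quotient by $G$ of $W\cap\mathbb{G}_m^N$, where $W\subseteq\mathbb{A}^N$ is defined by the terms of lowest $w_i$-weight of the $f_j$. As the coefficients vary, the sets $W\cap\mathbb{G}_m^N$ sweep out an affine bundle over $\mathbb{G}_m^N$. So the components of $W$ meeting the torus are conjugate over $\KK$, and they have the same initial ideal. If there were two of them, then the initial scheme of $W$ would have a multiple component. But this scheme is $V(z_{I_1},\ldots,z_{I_c})$, which is reduced.
\end{proof}

\begin{notation}
\label{sections}
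Write $\nu_i=\nu_{w_i}$. By $(*)$ and Lemma~\ref{places} there are integers $\lambda_i$ such that $H^0(X,L^k)$ is obtained by extension of scalars from
\[
V_k=\{h\in R_\KK\text{ of degree }k\chi\mid\nu_i(h)\geq k\lambda_i\text{ for all }i\}.
\]
The sections vanishing on $E$ form the subspace $V_k^+$ where all the inequalities are strict. In particular $(X,E,L)$ is defined over $\KK$. After multiplying by a power of the unit $z_{I_0}$, we may assume that $V_1$ is contained in the image of $S_\chi$.

Let $\theta=\sum b_\alpha z^\alpha$ be the generic element of $S_\chi$, and let $\mathbf{A}=\Spec\Qb[a_m,b_\alpha]$. Over the generic point of $\Spec\Qb[a_m]$, the condition $\theta\in V_1$ defines a linear subspace. We denote its closure in $\mathbf{A}$ by $\Sigma$. The generic point of $\Sigma$ gives a triple $(X,E,\Theta)$, where $\Theta$ is the divisor of $\theta$ as a section of $L$.
\end{notation}

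\section{Preliminaries: stable pairs and Frobenius lifts}
\label{prelim}

\subsection{Stable pairs}
\label{stablepairs}

We follow \cite{Kol23}. For $0<\epsilon\ll1$ the pair $(X,E+\epsilon\Theta)$ is stable. Let $\Mb$ be the closure of the image of $\Sigma$ in the coarse moduli space of stable pairs. It is a projective variety defined over $\Qb$. If $Y\to\Mb$ is a morphism from a normal projective model of $\Sigma$, then over a normal finite cover $Y'$ of $Y$ the generic pair extends to a stable family $\pi\colon(\fX,\fE+\epsilon\Theta)\to Y'$. We use the following facts.
\begin{enumerate}
\item[(K1)] For $\epsilon$ small enough, $K_{\fX/Y'}+\fE$ is $\mathbb{Q}$-linearly trivial over $Y'$, and $\Theta$ is $\mathbb{Q}$-Cartier and relatively ample \cite{KX20}.
\item[(K2)] Over the local ring of a prime divisor of $Y'$, with closed fiber $X_0$, the pair $(\fX,\fE+\epsilon\Theta+X_0)$ is log canonical. Stable pairs have finite automorphism groups \cite{Kol23}.
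\item[(K3)] For $k$ large and divisible, $\det\pi_*\cO(k(K_{\fX/Y'}+\fE+\epsilon\Theta))$ has positive degree on every complete curve which is not contracted in $\Mb$ \cite{KP17,PX17}.
\end{enumerate}

\subsection{Frobenius lifts and invariant valuations}

Any finite collection of objects over $\Qb$ is defined over a number field. \emph{For almost all $p$} means for all but finitely many primes of degree one of a sufficiently large such field. At these primes we can reduce our objects to $\ZZ/p^2$ and to $\mathbb{F}_p$.

For a function field $K$ over $\Qb$, let $\widetilde{K}$ be the local ring at the generic point of the reduction modulo $p^2$ of a model of $K$, and let $K_p=\widetilde{K}/p$. A \emph{Frobenius lift} is an endomorphism $\varphi$ of $\widetilde{K}$ of the form
\[
\varphi(g)=g^p+p\,\delta(g),\qquad\delta(g)\in K_p.
\]
Assume that one is given for almost all $p$. These lifts extend uniquely to finite extensions of $K$, and they extend to $K(x)$ once we choose $\varphi(x)\equiv x^p$ modulo $p$.

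\begin{definition}
Let $\mu$ be a divisorial valuation of $K$. An element $g\in K^*$ is \emph{tame} if $\mu(\delta(g))\geq p\mu(g)$ for almost all $p$. We say that $\mu$ is \emph{invariant} if all the elements of $K^*$ are tame.
\end{definition}

The tame elements form a group, because $g\mapsto\delta(g)/g^p$ takes products to sums. Invariance is inherited by the restriction of $\mu$ to a subfield preserved by the lifts, when this restriction is divisorial.

\begin{lemma}
\label{criterion}
Suppose that there is a tame element $q$ with $\mu(q)\neq0$, and that the residue field of $\mu$ is algebraic over the subfield generated by the residues of the tame units. Then $\mu$ is invariant.
\end{lemma}

\begin{proof}
Choose a uniformizer $t$ and tame units $y_2,\ldots,y_r$ whose residues form a transcendence basis. These are \'etale coordinates at the generic point of the divisor, and they remain so for almost all $p$. Let $\varphi_0$ be the lift which raises them to the $p$-th power. Every element of $K^*$ is tame for $\varphi_0$. The difference $(\varphi-\varphi_0)/p$ is a Frobenius-twisted derivation. It defines a $p$-linear map $\Omega^1_{K_p}\to K_p$, which sends $d\log g$ to $(\delta(g)-\delta_0(g))/g^p$. This map takes $\mu$-integral values on $d\log q,d\log y_2,\ldots,d\log y_r$. If $p\nmid\mu(q)$, these are a basis of the forms with logarithmic poles along $\mu$. So it takes an integral value on every $d\log g$.
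\end{proof}

\section{Linearization of invariant valuations}
\label{linearization}

\begin{definition}
A \emph{Frobenius affine space} is an affine space $\Spec\Qb[u_1,\ldots,u_r]$ with:
\begin{enumerate}
\item a grading by a lattice, such that the degrees of the $u_i$ are pairwise nonproportional and lie in an open half-space;
\item for almost all $p$, a Frobenius lift $\varphi$ of $(\ZZ/p^2)[u_1,\ldots,u_r]$ which multiplies degrees by $p$.
\end{enumerate}
\end{definition}

\begin{theorem}
\label{monomial}
Let $\mu_1,\ldots,\mu_s$ be invariant valuations of the function field of a Frobenius affine space. Then, after a graded change of coordinates, all the $\mu_l$ are monomial.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the group of graded automorphisms. An element of $\Gamma$ sends $u_i$ to a nonzero multiple of $u_i$ plus nonlinear terms. So $\Gamma$ is the semidirect product of a unipotent group and the diagonal torus $T$, and its Lie algebra consists of the vector fields of degree zero. Let $\mathfrak{g}$ be the subspace of those which are logarithmic along all the $\mu_l$. We claim that taking linear parts maps $\mathfrak{g}$ onto the Lie algebra of $T$. The formation of $\mathfrak{g}$ commutes with reduction for almost all $p$, so we may prove this over $\mathbb{F}_p$.

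Let $\xi=\frac1p\varphi^*$ be the $p$-linear operator on $1$-forms given by $\xi(dg)=g^{p-1}dg+d\delta(g)$, extended multiplicatively to $r$-forms. Let $C$ be the Cartier operator. For a rational vector field $v$ define a rational vector field $\kappa(v)$ by
\[
\langle\kappa(v),\alpha\rangle\,\eta=C\big(\langle v,\xi(\alpha)\rangle\,\xi(\eta)\big),
\]
where $\alpha$ is a $1$-form and $\eta$ is a nonzero $r$-form. The right side is linear in both $\alpha$ and $\eta$, so this is well defined. If $v$ is polynomial, then so is $\kappa(v)$.

Let $\mu$ be one of the $\mu_l$, with uniformizer $t$. From $\xi(d\log g)=d\log g+d(\delta(g)/g^p)$ we see that $\xi$ preserves the forms with logarithmic poles along $\mu$. Also, $C$ maps $t^{1-p}\Omega^r(\log\mu)$ into $\Omega^r(\log\mu)$. Hence $\kappa(v)$ is logarithmic along $\mu$ as soon as $t^{p-1}v$ is. For large $p$ this applies to the Euler fields $v_k=u_k\partial/\partial u_k$.

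It remains to compute their linear parts. Write $\xi(du_i)=\sum_kJ_{ik}du_k$. Then
\[
\kappa(v_k)(u_i)=\tr(u_kJ_{ik}\det J),
\]
where $\tr$ sends $u^{p\beta}(u_1\cdots u_r)^{p-1}$ to $u^\beta$ and kills the other monomials. This is homogeneous of the same degree as $u_i$. Fix a Euclidean norm on the grading lattice and define the length of $u^\beta$ as $\sum\beta_i\|\deg u_i\|$. By the triangle inequality and nonproportionality, $u_i^p$ is strictly shorter than every other monomial of its degree. As $v_k(u_i^p)=0$, we obtain
\[
u_kJ_{ik}=\mathbf{1}_{i=k}\,u_i^p+\text{longer terms},\qquad\det J=(u_1\cdots u_r)^{p-1}+\text{longer terms}.
\]
Therefore the linear part of $\kappa(v_k)$ is $v_k$, which proves the claim.

Back in characteristic zero, let $\Gamma'\subseteq\Gamma$ be the closed subgroup preserving all the spaces of polynomials $\{g\mid\mu_l(g)\geq e\}$. Its Lie algebra contains $\mathfrak{g}$, so $\Gamma'$ surjects onto $T$. Thus $\Gamma'$ contains a maximal torus of $\Gamma$, which after conjugation is $T$. Then each of these spaces is spanned by monomials.
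\end{proof}

\section{The Frobenius lift of the parameter space}
\label{lift}

\subsection{Lifting sections}

Let $B$ be a $\ZZ/p^2$-algebra with chosen elements $a_m$. Let $\psi$ be the $B$-linear operator on Laurent polynomials which sends $z^{p\alpha}$ to $z^\alpha$ and kills the other monomials. Define
\[
\tau(h)=\psi\big((g_1\cdots g_c)^{p-1}h\big),\qquad\Psi(h)=\tau(h^p).
\]
All the exponents in $(g_1\cdots g_c)^{p-1}$ have entries greater than $-p$. Hence $\tau$ does not create poles along the coordinate hyperplanes. Moreover $\tau(1)=1$, since a nonzero element of $pM$ has an entry which is at most $-p$. We write $h^{[p]}$ for $h$ with its coefficients raised to the $p$-th power.

\begin{lemma}
\label{psi}
The following hold.
\begin{enumerate}
\item $\Psi(h)\equiv h^{[p]}$ modulo $p$, and $\Psi(hh')=\Psi(h)\Psi(h')$.
\item For $\gamma_l\in B$ we have
\[
\Psi\Big(\sum_l\gamma_lh_l\Big)=\sum_l\gamma_l^p\Psi(h_l)+p\sum_{|\beta|=p}n_\beta\gamma^\beta\tau(h^\beta),
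\]
where the $n_\beta$ are integers.
\item $\tau(f_jh)$ is a multiple of $f_j^{[p]}$ modulo $p$.
\item If $h$ is homogeneous with leading term $\gamma z^\alpha$, then $\Psi(h)=\gamma^pz^\alpha+$ smaller terms.
\item If $w$ is nonnegative on the $M_j$ and $h$ has $w$-weight at least $\lambda$, then $\tau(h)$ has $w$-weight at least $\lambda/p$.
\end{enumerate}
In particular, the class of $\Psi(h)$ modulo the $\Psi(f_j)$ depends only on the class of $h$ modulo the $f_j$.
\end{lemma}

\begin{proof}
We have $\tau(g(z^p)h)=g\tau(h)$. Writing $h^p=h^{[p]}(z^p)+ph_1$, we get $\Psi(h)=h^{[p]}+p\tau(h_1)$. With the same notation for $h'$, both sides of the product formula equal
\[
h^{[p]}h'^{[p]}+p\,h^{[p]}\tau(h_1')+p\,h'^{[p]}\tau(h_1).
\]
Part (2) is the multinomial theorem. Part (3) holds because $g_j^p\equiv g_j^{[p]}(z^p)$ modulo $p$. For (4) and (5), note that $g_j$ has leading term $1$ and $w$-weight at least $0$. The last assertion follows from (1), (2), and (3).
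\end{proof}

Take $B=(\ZZ/p^2)[a_m,b_\alpha]$. Then $\Psi(f_j)$ is again of the form \eqref{equations}, since it is a polynomial and the exponents of $\Psi(f_j)/z_{I_j}$ lie in $P$. Also, $\Psi(\theta)$ is a polynomial of degree $\chi$. So we can define a Frobenius lift $\varphi$ of $B$ by
\begin{equation}
\label{phi}
\varphi(f_j)=\Psi(f_j),\qquad\varphi(\theta)=\Psi(\theta).
\end{equation}
Here and below $\varphi$ acts on a polynomial in $z$ through its coefficients. Put $\deg a_m=(m,0)$ and $\deg b_\alpha=(\alpha,1)$ in $\ZZ^N\oplus\ZZ$. By Observation~\ref{grobner}, this makes $\mathbf{A}$ a Frobenius affine space.

\begin{example}
\label{conic}
Consider the conic $z_1z_2+a_1z_0z_2+a_2z_0z_1+a_3z_0^2=0$ with boundary $z_0=0$. It acquires a node along the nontoric divisor $a_3'=a_3-a_1a_2=0$. We have
\[
\varphi(a_3)=\sum_{k=0}^p\binom{2p-1}{k}\binom{2p-1-k}{p-1}^2(a_3')^k(a_1a_2)^{p-k}.
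\]
The first term is $\varphi(a_1a_2)$, and the terms with $0<k<p$ vanish modulo $p^2$. So $\varphi(a_3')$ is a unit times $(a_3')^p$. The divisor is invariant, and it is toric in the coordinates $a_1,a_2,a_3'$.
\end{example}

\subsection{The space $\Sigma$}

\begin{observation}
\label{basechange}
Let $V$ be a subspace of a graded piece of $\KK[z]$ or of $R_\KK$ defined by finitely many conditions $\nu_i\geq\lambda$. The divisors in the proof of Lemma~\ref{places} are smooth over a dense open subset of $\Spec\ZZ[a_m]$. By generic freeness, after shrinking this subset the formation of $V$ commutes with every base change.

Now let $K\supseteq\KK$ be a function field with Frobenius lifts extending \eqref{phi} on the $a_m$, and apply this to $a_m\mapsto\varphi(a_m)\in\widetilde{K}$. For almost all $p$, the $\widetilde{K}$-span $\varphi^*V$ of $\varphi(V)$ consists exactly of the elements which, modulo the $\varphi(f_j)$, have representatives of the prescribed weights. The same holds modulo $p$. By Lemma~\ref{psi}(5), $\Psi$ maps $V\otimes\widetilde{K}$ into $\varphi^*V$.
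\end{observation}

\begin{proposition}
\label{sigma}
The grading and the lifts \eqref{phi} make $\Sigma$ a Frobenius affine space.
\end{proposition}

\begin{proof}
Fix $i$, and let $\Sigma_i\subseteq\mathbf{A}$ be defined like $\Sigma$ by the single condition $\nu_i(\theta)\geq\lambda_i$. Assume that $\Sigma_i\neq\mathbf{A}$. Choose a basis $e_l$ of $\KK[z]_\chi$ adapted to the filtration by $\nu_i$, and write $\theta=\sum\gamma_le_l$. Let $\mu_i$ be the valuation which is trivial on $\KK$ and monomial in the $\gamma_l$, with
\[
\mu_i(\gamma_l)=\lambda_i-\ell_l,\qquad\ell_l=\min(\lambda_i,\nu_i(e_l)).
\]
Its center is $\Sigma_i$. By \eqref{phi} and Lemma~\ref{psi}(2),
\[
\sum_l\varphi(\gamma_l)\varphi(e_l)=\sum_l\gamma_l^p\Psi(e_l)+p\sum_\beta n_\beta\gamma^\beta\tau(e^\beta).
\]
By Lemma~\ref{psi}, the coefficient of each $\gamma^\beta$ on the right has a representative of $w_i$-weight at least $\frac1p\sum_k\beta_k\ell_k$. By Observation~\ref{basechange}, $\gamma^\beta$ can occur in $\varphi(\gamma_l)$ only if this number is at most $\ell_l$, that is, only if $\mu_i(\gamma^\beta)\geq p\mu_i(\gamma_l)$. So the $\gamma_l$ are tame. The $a_m$ are tame as well, and $\mu_i$ is invariant by Lemma~\ref{criterion}.

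By Theorem~\ref{monomial}, in suitable homogeneous coordinates all the $\Sigma_i$ are coordinate subspaces. Their intersection is then irreducible, and it has the same generic fiber over $\Spec\Qb[a_m]$ as $\Sigma$. So $\Sigma$ is a coordinate subspace. By Observation~\ref{basechange}, $\varphi$ maps the generic point of $\Sigma$ modulo $p^2$ into $\Sigma$. Hence it preserves the ideal of $\Sigma$.
\end{proof}

\section{Stable limits and the Frobenius lift}
\label{stablelimits}

Let $u_1,\ldots,u_r$ be homogeneous coordinates on $\Sigma$. Coarsen the grading to a $\ZZ$-grading in which they have positive degrees $n_i$, and let $\overline{\Sigma}=\PP(1,n_1,\ldots,n_r)$. Let $Y$ be the normalization of the closure of the graph of $\overline{\Sigma}\dashrightarrow\Mb$. Choose $\pi\colon\fX\to Y'$ as in \S\ref{stablepairs}, and let $K'$ be the function field of $Y'$.

\subsection{The lattice of sections}

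Let $\cO$ be the local ring of a prime divisor of $Y'$, with uniformizer $t$ and closed fiber $X_0$. If $k\Theta$ is Cartier, define the lattice
\[
\cV_k=\theta^k\cdot H^0(\fX_\cO,\cO_\fX(k\Theta))\subseteq V_k\otimes K'.
\]

\begin{lemma}
\label{lattice}
The following hold.
\begin{enumerate}
\item The divisor of the relative form $\omega$ on $\fX_\cO$ is $-\fE$.
\item Fix $k$. For almost all $p$, the operator $\tau$ sends any product of $p$ elements of $\cV_k$, modulo $p$, into the span over the reduction of $\cO$ of the elements $h^{[p]}$, $h\in\cV_k$.
\item If the $a_m$ and $b_\alpha$ lie in $\cO$, then $\cV_k\subseteq R_\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (K1), and since $X_0$ is reduced and connected, $t^e\omega$ has divisor $-\fE$ for some $e\in\ZZ$.

Suppose first that $a_m\in\cO$. The closed fiber of $\Spec R_\cO$ is reduced, and $\widehat{\omega}$ generates the relative dualizing sheaf. So each component of this fiber gives a divisorial valuation $\nu$ with $\nu(t)=1$, along which $\widehat{\omega}\wedge d\log t$ has a simple pole. Now $\Spec R_\cO$ is birational to $\fX_\cO\times\overline{G}$, where $\overline{G}$ is a smooth toric compactification of $G$. By (K2), the product of $(\fX_\cO,\fE+\epsilon\Theta+X_0)$ with the toric pair $\overline{G}$ is log canonical. The log discrepancy of $\nu$ is therefore
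\begin{equation}
\label{discrepancy}
e-\epsilon\,\nu(\Theta)\geq0.
\end{equation}
In particular $e\geq0$. This conclusion holds for arbitrary $a_m$, because rescaling $z$ by $t^{sw_0}$ with $s\gg0$ makes the coefficients integral and preserves $\widehat{\omega}$.

Next reduce modulo $p$. Let $C$ be the relative Cartier operator, and denote base change by Frobenius by $[p]$. On the torus $C(h\,d\log z)=\psi(h)\,d\log z$, and $C$ commutes with residues. Writing $1/g_j=g_j^{p-1}/g_j^p$, we get
\[
C(h\widehat{\omega})=\tau(h)\,\widehat{\omega}^{[p]}.
\]
The same formula holds for $\omega$ when $h$ has degree zero. For almost all $p$, the family is flat with geometrically $S_2$ fibers, and $(\fX_\cO,\fE)$ is log smooth over $\cO$ outside codimension $2$. So $\fX_\cO^{[p]}$ is $S_2$, and $C$ takes regular logarithmic forms to regular logarithmic forms. As
\[
C(t^e\omega)=t^{e-pe}(t^e\omega)^{[p]},
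\]
we get $e\leq0$, which proves (1).

Let $h$ be a product as in (2). Then $h/\theta^{pk}$ is a section of $\cO_\fX(pk\Theta)$. By (1), $\tau(h)/(\theta^{[p]})^k$ is a section of $\cO(k\Theta^{[p]})$ on $\fX_\cO^{[p]}$. Global sections commute with reduction for almost all $p$, and with the flat base change by Frobenius. This proves (2).

In the situation of (3), \eqref{discrepancy} now gives $\nu(\Theta)=0$. Thus $\nu(h)\geq k\nu(\theta)\geq0$ for $h\in\cV_k$ and for every component of the closed fiber of $\Spec R_\cO$. As this fiber is reduced, $h\in R_\cO$.
\end{proof}

\subsection{Invariance of the boundary divisors}

\begin{proposition}
\label{invariant}
Every prime divisor of $Y$ which is not the strict transform of a divisor of $\Sigma$ defines an invariant valuation.
\end{proposition}

\begin{proof}
Choose a prime divisor of $Y'$ above the given one, with valuation $\mu$ and local ring $\cO$. We apply Lemma~\ref{criterion} to an extension of $\mu$. Take $k$ large and divisible, so that (K3) applies to $k/\epsilon$, the sheaves $\pi_*\cO(k\Theta)$ and $\pi_*\cO(2k\Theta)$ are locally free and compatible with base change, and $\cV_k$ embeds $X_0$ as an intersection of quadrics. We also ask that $\cV_k\cdot\cV_k=\cV_{2k}$, and that $\cV_k^+=\cV_k\cap(V_k^+\otimes K')$ generates the twisted ideal sheaf of $\fE$.

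\emph{Step 1: a frame compatible with $\Psi$.} Choose a basis $e_1,\ldots,e_s$ of $\cV_k$ with strictly increasing leading monomials, and a basis $h_l$ of $\cV_k^+$. Adjoin indeterminates $x_{il},x_l$ to $K'$, and extend $\mu$ so that they are units with algebraically independent residues. Put
\[
e_i'=\sum_{l\leq i}x_{il}e_l,\qquad h'=\sum_lx_lh_l.
\]
By Observation~\ref{basechange} and Lemma~\ref{psi}(4), $\Psi(e_i')$ is a combination of the $\varphi(e_l)$ with $l\leq i$, and $\Psi(h')$ is a combination of the $\varphi(h_l)$. The coefficients are congruent to $x_{il}^p$ and $x_l^p$ modulo $p$. We take them as $\varphi(x_{il})$ and $\varphi(x_l)$. Then $\varphi$ and $\Psi$ agree on the $e_i'$, on $h'$, on $\theta$, and on all their products.

\emph{Step 2: the structure constants are tame.} Express $\theta^k$ and $h'$ in the basis $e_i'$. Express all the products $e_i'e_l'$ in a basis of $\cV_{2k}$ chosen among them. Each of these relations has the form $\sigma=\sum\gamma_l\sigma_l$ with $\mu(\gamma_l)\geq0$. Applying $\varphi$ and $\Psi$ and comparing the results by Lemma~\ref{psi}(2), we obtain
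\[
\sum_l\delta(\gamma_l)\,\sigma_l^{[p]}=\sum_\beta n_\beta\gamma^\beta\tau(\sigma^\beta)\pmod p.
\]
By Lemma~\ref{lattice}(2), $\mu(\delta(\gamma_l))\geq0$. So every $\gamma_l$ with nonzero residue is a tame unit.

\emph{Step 3: the center on $\overline{\Sigma}$.} Recall that $\delta(u_l)$ is a homogeneous polynomial of degree $pn_l$. If $\mu$ has a center on $\Sigma$, it follows that each $u_l$ with nonzero residue is tame. Otherwise $\min_l\mu(u_l)/n_l<0$, and every $u_l$ which attains this minimum is tame. So are the units $u_l^{n_i}/u_i^{n_l}$ formed from these coordinates. In both cases, the function field of the center on $\overline{\Sigma}$ is algebraic over a subfield generated by residues of tame units.

\emph{Step 4: the residue field.} Let $F$ be the algebraic closure of the field generated by the residues of the tame units. By Step 2, the image of $X_0$ under the $e_i'$ is defined over $F$, together with the sections $\theta^k$ and $h'$. The support of $\fE|_{X_0}$ is a union of components of the divisor $h'=0$, so it is defined over $F$ too. Hence the point of $\Mb$ given by the closed fiber is defined over $F$. Since $Y'\to\overline{\Sigma}\times\Mb$ is finite, Step 3 shows that $F$ contains the residue field of $\cO$.

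The matrix $(x_{il})$ relates two embeddings of the same stable pair, both defined over $F$, and it matches the two copies of $\theta^k$. By (K2) there are finitely many such matrices, so the residues of the $x_{il}$ lie in $F$. The residues of the $x_l$ are then determined by $h'$, because $\cV_k^+$ is saturated in $\cV_k$. So $F$ contains the whole residue field.

\emph{Step 5: a tame element of nonzero value.} If $\mu$ has no center on $\Sigma$, Step 3 provides one. Otherwise its center has codimension at least $2$ in $\Sigma$. Let $q$ be the product of the leading coefficients of the $e_i'$. By Step 1 and Lemma~\ref{psi}(4), $\varphi(q)=q^p$. So $q$ is tame, and we show that $\mu(q)>0$.

Consider the Pl\"ucker coordinate of $V_k\subseteq R_\KK$ indexed by the leading monomials of the $e_i$. It is a rational section of $(\det\pi_*\cO(k\Theta))^{-1}$, and its order along our divisor is $\mu(q)$. By Lemma~\ref{lattice}(3) and the normality of $Y'$, it is regular on the preimage of $\Sigma$. A general point of our divisor lies on a complete curve contracted to a point of $\Sigma$. If $\mu(q)=0$, then $\det\pi_*\cO(k\Theta)$ has nonpositive degree on this curve. But the curve is not contracted in $\Mb$, and $K_{\fX/Y'}+\fE\sim0$ by Lemma~\ref{lattice}(1). This contradicts (K3).

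By Lemma~\ref{criterion} the extended valuation is invariant, and hence so is its restriction to the function field of $Y$.
\end{proof}

\section{Study of the KSBA compactification}
\label{study}

\subsection{The toric cover}

\begin{theorem}
\label{main}
Let $(X,E,L)$ be a maximal complete intersection. Then $Y$ is a toric variety, and $\Mb$ admits a finite surjective morphism from a projective toric variety.
\end{theorem}

\begin{proof}
Let $D_1,\ldots,D_s$ be the prime divisors of $Y$ which do not come from $\Sigma$. By Propositions~\ref{sigma} and \ref{invariant} and Theorem~\ref{monomial}, their valuations $\mu_l$ are monomial in suitable coordinates on $\Sigma$. As $\Sigma$ is an affine space, the $D_l$ generate $\Cl(Y)$. So there is an ample divisor $H=\sum d_lD_l$. The space $H^0(Y,kH)$ consists of the polynomials $g$ with $\mu_l(g)\geq-kd_l$ for all $l$, and it is spanned by monomials. The section ring of $H$ is therefore a semigroup algebra, and $Y$ is toric.

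The Stein factorization of $Y\to\Mb$ is defined by a semiample divisor, which is linearly equivalent to a torus-invariant one. So it factors through a projective toric variety which is finite over $\Mb$.
\end{proof}

\subsection{The conjecture of Hacking, Keel, and Yu}

\begin{observation}
\label{complete}
Let $(X,E,\Theta)$ be as in Conjecture~\ref{hky}. Then $X$ is rationally connected \cite{KX16}, so line bundles extend uniquely to deformations of $X$. The pair $(X,E)$ has unobstructed deformations \cite{FP22}, and $H^1(X,\Theta)=H^1(X,K_X+E+\Theta)=0$. So the moduli stack of triples is smooth and $Q$ is irreducible. Consequently, if $(X,E,\cO(\Theta))$ is a maximal complete intersection and all small deformations of $(X,E)$ come from varying the $a_m$, then $\overline{Q}=\Mb$.
\end{observation}

Let $A$ be smooth, with toric divisors $D_i$, and put $\partial_j=\sum_{i\in I_j}D_i$. Assume that $|\partial_j|$ is base point free for $j\geq1$, and let $X_j\in|\partial_j|$ be general. Then $X=X_1\cap\ldots\cap X_c$ is smooth and $E=\partial_0|_X$ is an anticanonical simple normal crossing divisor. Let $\Delta_j$ be the polytope of $\partial_j$.

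\begin{theorem}
\label{nef}
Assume that $X$ is connected, that $E$ has a $0$-stratum, that $A\setminus\partial_0$ is affine, and that the origin is a vertex of the convex hull of $\Delta_1,\ldots,\Delta_c$. Then Conjecture~\ref{hky} holds for $(X,E,\Theta)$ whenever $\cO(\Theta)$ is trivial on $X\setminus E$.
\end{theorem}

The condition on the origin is automatic if the rays indexed by $I_0$ span $M_\mathbb{R}^\vee$, because the sum of their generators is then positive on $\Delta_j\setminus\{0\}$.

\begin{proof}
Take for $P$ the cone generated by the $\Delta_j$. After a small deformation the coefficients are algebraically independent, and we have a maximal complete intersection. By Observation~\ref{complete} it suffices to show that the Kodaira--Spencer map is surjective. Put $B=\partial_0+X_1+\ldots+X_c$, so that $K_A+B\sim0$. As $H^1(\cO_A)=0$, we must show that the composition
\[
\bigoplus_jH^0(X_j,N_{X_j/A})\longrightarrow H^1(A,T_A(-\log B))\longrightarrow H^1(X,T_X(-\log E))
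\]
is surjective.

The cokernel of the first map embeds in $H^1(T_A(-\log\partial_0))$. The toric logarithmic tangent bundle is trivial, so this group embeds in $\bigoplus_{i\notin I_0}H^1(D_i,N_{D_i/A})$. By adjunction $N_{D_i/A}=K_{D_i}+B|_{D_i}$. Its first cohomology is a Hodge piece of $H^{\dim D_i+1}(D_i\setminus B)$, which vanishes because $D_i\setminus B$ is affine.

Let $n=\dim X$. After contraction with the volume forms, the second map is a Hodge piece of the iterated residue $H^{n+c}(A\setminus B)\to H^n(X\setminus E)$. Each of the $c$ residues is surjective, since the next term in its Gysin sequence is the cohomology of a smooth affine variety in degree above its dimension.
\end{proof}

\begin{theorem}
\label{examples}
The pairs $(Z,D)$ of Theorem~\ref{introexamples} have crepant simple normal crossing models with a $0$-stratum, and these satisfy Conjecture~\ref{hky} for every $\Theta$.
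\end{theorem}

\begin{proof}
\emph{Type (1).} We construct $A$ from $\PP^{n+c}$, placing all the exceptional divisors in $\partial_0$. First blow up $V(y_1,\ldots,y_k)$. The $j$-th linear system is now contained in $|\partial_j|$ and has base ideal $\cO(-\partial_j)+\cO(-F_j)$, with $F_j$ effective and supported on $\partial_0$. Fix $i\in I_j$. Among the components of $F_j$ which meet $D_i$, choose one of maximal multiplicity $e$, and blow up its intersection with $D_i$. After removing the fixed part, all the linear systems again have the stated form. The chosen component no longer meets $D_i$, and the new one has multiplicity $e-1$ in $F_j$. After finitely many steps $D_i$ is disjoint from $F_j$, and it remains so under later blow ups. Doing this for all $i$ and $j$ makes the systems base point free.

The ideal $(x_{j1}\cdots x_{jd_j},y_1,\ldots,y_k)$ is radical, so these systems are complete. Every nonzero lattice point of $\Delta_j$ has positive degree in $y$, so the origin is a vertex. The iterated residue of $\omega$ along a component of $Z\cap V(y_1,\ldots,y_k)$ is the toric form of that linear space, so $E$ has a $0$-stratum.

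By the Lefschetz theorem for general hyperplane sections of smooth quasi-projective varieties \cite{GM88}, $X\setminus E$ is connected and $H^2(X\setminus E,\ZZ)=H^2(\mathbb{G}_m^{k-1},\ZZ)$. This group is torsion free of weight $4$, so $H^2(X,\ZZ)$ is generated by the components of $E$. As $H^1(\cO_X)=0$, every line bundle on $X$ is trivial on $X\setminus E$, and Theorem~\ref{nef} applies.

\emph{Type (2).} By Bertini's theorem $Z$ and $D$ are smooth away from $o=V(x_1,\ldots,x_n,y)$. At $o$ the variety $Z$ is smooth with coordinates $x_1,\ldots,x_n$, and $D$ is given by $x_1\cdots x_n+g=0$. Blow up $o$. Then blow up the $n$ coordinate hyperplanes of the exceptional divisor $E_0\cong\PP^{n-1}$, one after the other. As in type (1), this removes the base locus of the family of divisors $x_1\cdots x_n+g=0$, so the total boundary $E$ has simple normal crossings. All the exceptional divisors have discrepancy $-1$, and $E_0$ contains $0$-strata.

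This is a maximal complete intersection in $A=\PP^{n+1}$, with $P$ generated by the exponents which occur. Indeed, a nonzero element of $P$ has either positive degree in $y$, or degree zero in $y$ and negative degree in $x_0$. So $P$ contains no line and allows no further monomials. Every line bundle is trivial on $Z\setminus D$, because $D$ generates the Picard group of $Z$.

A small deformation of a blow up along a smooth center is again such a blow up \cite{FN71}, and $Z$ deforms as a hypersurface. So a small deformation of $(X,E)$ comes from a hypersurface with a hyperplane section having a point of multiplicity $n$, whose tangent cone consists of $n$ independent hyperplanes. Its equation is again of type (2). We conclude by Observation~\ref{complete} and Theorem~\ref{main}.
\end{proof}

\begin{remark}
\label{limits}
Our argument uses that the equations are parametrized by an affine space. For an arbitrary pair one would have to use a stratum of a Hilbert scheme, which might not be normal. Frobenius lifts modulo $p^2$ need not extend to normalizations: the lift $t\mapsto t^p+pt^{2-p}$ preserves $(\ZZ/p^2)[t^2,t^3]$ but not $(\ZZ/p^2)[t]$. We do not know whether this happens for the spaces $\overline{Q}$.
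\end{remark}

\end{document}
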